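# BENDING AND THE FAILURE OF CANNON–THURSTON MAPS IN HIGHER DIMENSIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper deals with limit sets of finitely generated discrete groups in rank one symmetric spaces, and with the problem of extending their orbit maps to infinity.

In hyperbolic 3-space such an extension always exists, and connected limit sets are locally connected. We show that both statements fail in dimension four, already for closed surface groups. In sufficiently high dimension they fail for surface groups without parabolic elements. The examples are obtained by bending a fibered group until an accidental parabolic appears, and then pairing two spheres tangent at its fixed point by a dilation.

*Mathematics Subject Classification.* 30F40, 20F65, 20F67, 22E40.

## 1. Introduction and formulation of main results

Let $G$ be a word hyperbolic group acting discretely and faithfully on a rank one symmetric space $X$. A *Cannon–Thurston map* for $G$ is a continuous extension of an orbit map $G\to X$ to the Gromov boundary $\partial G$. It is an equivariant map of $\partial G$ onto the limit set $\Lambda(G)$.

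For geometrically finite groups such maps go back to W. Floyd [Fl]; the complex hyperbolic version is in B. Apanasov's paper [Ap, §3]. J. Cannon and W. Thurston [CT] found them for fibers of closed hyperbolic 3-manifolds. Finally, M. Mj [Mj1, Mj2] constructed them for all finitely generated Kleinian groups in $\mathbb H^3$, with or without parabolic elements. He deduced that connected limit sets of these groups are locally connected. The first part of the following problem is raised in his survey [Mj3], and the second is its topological counterpart.

**Problem.** *Let a closed surface group act freely and properly discontinuously by isometries on $\mathbb H^n$, $n\ge4$, or on another rank one symmetric space. Does it have a Cannon–Thurston map? Is a connected limit set of a finitely generated discrete group in such a space locally connected?*

O. Baker and T. Riley [BR] found a free subgroup of a hyperbolic group with no Cannon–Thurston map. Y. Matsuda and S. Oguni [MO] extended this to all non-elementary hyperbolic groups as subgroups. Those examples act on Cayley graphs, and we know of no earlier example in a rank one symmetric space. We answer both questions negatively, in the lowest possible real hyperbolic dimension.

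**Theorem 5.1.** *There is a discrete group $S\subset\operatorname{Isom}^+\mathbb H^4$, isomorphic to the fundamental group of a closed orientable surface, whose limit set is connected but not locally connected. In particular, there is no continuous equivariant map $\partial S\to\partial\mathbb H^4$.*

This group contains parabolic elements, but they are not the cause of the phenomenon:

**Theorem 5.2.** *For all sufficiently large $n$ there is such a surface group in $\operatorname{Isom}^+\mathbb H^n$ all of whose non-trivial elements are loxodromic.*

**Corollary 5.3.** *Discrete closed surface groups with connected, non-locally connected limit sets, and hence without Cannon–Thurston maps, exist in $\mathbb H^n_{\mathbb R}$ and $\mathbb H^n_{\mathbb C}$ for $n\ge4$, in all quaternionic hyperbolic spaces, and in the Cayley plane.*

On the way we obtain free groups of finite rank without Cannon–Thurston maps (Theorem 4.1).

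Our proof of Theorem 5.2 uses a construction in [Ap]. In [Ap, §5] a group is bent along a closed geodesic of high codimension, using the compact part of the centralizer of its holonomy. A wide collar keeps the group discrete, and such deformations lead to accidental parabolics. In Section 3 we bend a *fibered* group in this way, and stop when the first accidental parabolic appears. We then tilt the fibration so that this parabolic is transverse to it. The new fiber $D$ is a free group with a limit point $p$ at which a horoball is disjoint from all its other $D$-translates.

Our next step resembles [Ap, §4], where the holonomy at the tangency point of two spheres is changed from a translation to a screw translation. The group stays discrete, but the conjugacy at infinity ceases to be quasiconformal. In Section 4 we take two spheres tangent at $p$ and use a dilation in place of the translation. The group again stays discrete, and now it is continuity at infinity that is lost. Section 5 closes the resulting free group up to a surface group.

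Several other ideas are borrowed. Doubling fibered manifolds in $S^3$, with parabolics at points of tangency, is due to M. Kapovich and L. Potyagailo [KP]. The obstruction, a loxodromic fixed point lying in the limit set of a complementary free factor, is modelled on [BR]. Pairing tangent circles by a loxodromic element is a classical example in the theory of the Poincaré polyhedron theorem, see [Ma]. Necklaces of spheres are a standard tool, cf. [GLT].

## 2. Limit sets and doubles of fibered groups

Here we fix notation and prove two general lemmas. We identify $\operatorname{Isom}\mathbb H^{m+1}$ with the Möbius group of $S^m=\mathbb R^m\cup\{\infty\}$, and write $\Omega(G)=S^m\setminus\Lambda(G)$.

We use the following standard facts about a non-elementary discrete group $G$ (see [Ma]). It acts properly on $\mathbb H^{m+1}\cup\Omega(G)$, and every open subset of $S^m$ on which it acts properly lies in $\Omega(G)$. Its limit set is perfect and is contained in every non-empty closed invariant set. Finite index subgroups and infinite normal subgroups have the same limit set.

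We also use the following test:

$(*)$ *If $g\in G$ maps a compact set $K$, $\emptyset\ne K\ne S^m$, into its interior, then $g$ is loxodromic.*

Indeed, $g$ has infinite order. If it were parabolic, its fixed point would lie in $\operatorname{int}K$, by forward iteration of a point of $K$. It would also lie outside $\operatorname{int}K$, by backward iteration of a point not in $K$.

**Lemma 2.1.** *The limit set of a finitely generated one-ended discrete group is connected.*

*Proof.* Map a Cayley graph equivariantly into $\mathbb H^{m+1}$; this map is proper. Take the unbounded component of the complement of the ball of radius $j$ in the graph. The closures of the images of these components in $\mathbb H^{m+1}\cup S^m$ form a decreasing sequence of continua, whose intersection is the limit set. □

Let $Q=\{x\in\mathbb R^m: 2\le x_m\le3\}$. Any slab between two parallel hyperplanes can be taken to $Q$ by a similarity.

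**Definition 2.2.** A non-elementary discrete Möbius group $D$ of $S^m$, $m\geq3$, is *admissible* if it is free of finite rank and:

(a) $\infty\in\Lambda(D)$;

(b) $d(S^m\setminus\operatorname{int}Q)\subset\operatorname{int}Q$ for every $d\in D\setminus\{1\}$;

(c) $\mathbb R^m\setminus\operatorname{int}Q$ lies in a connected $D$-invariant open set $O_D\subset\Omega(D)$.

By (b), $\Lambda(D)\subset Q\cup\{\infty\}$.

Our admissible groups come from the following algebraic construction. Let $\varphi:\Gamma\to\mathbb Z$ be a homomorphism with kernel $F$, and let $\Gamma_1,\Gamma_2\subset\Gamma$ be subgroups on which $\varphi$ is non-zero. Put $\mathcal A=\Gamma/\Gamma_1\sqcup\Gamma/\Gamma_2$. Let $W$ be the free product of groups $\langle\sigma_A\rangle$ of order two, $A\in\mathcal A$, and set
$$G=W\rtimes\Gamma. \tag{2.1}$$
Let $\sigma_1,\sigma_2$ correspond to the two trivial cosets, and write $\Delta=\langle\sigma_1,\sigma_2\rangle$ and $u=\sigma_1\sigma_2$.

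Extend $\varphi$ to $G$ by zero on $W$. Let $\psi:G\to\Delta$ kill $\Gamma$ and send $\sigma_A$ to $\sigma_i$ for $A\in\Gamma/\Gamma_i$. On the index two subgroup $G'=\psi^{-1}\langle u\rangle$ define $\ell:G'\to\mathbb Z$ by $\psi(g)=u^{\ell(g)}$. The *tilted fiber* is
$$D=\ker\,(\varphi+\ell:G'\to\mathbb Z). \tag{2.2}$$

**Lemma 2.3.** (1) *The group $D$ contains $F$ and meets every conjugate of $\Delta$ trivially.*

(2) *It is the fundamental group of a finite graph of groups whose vertex groups are copies of $F$. The edges at each vertex correspond to the $F$-orbits in $\mathcal A$, and the edge groups are the corresponding stabilizers in $F$.*

*Proof.* Both $\varphi$ and $\ell$ vanish on $F$. On a conjugate of $u^k$ we have $\varphi=0$ and $\ell=\pm k$. This gives (1).

The group $G$ acts on the Cayley tree $T$ of $W$, with vertex set $W=G/\Gamma$. The edges at the base vertex are indexed by $\mathcal A$. The subgroup $G'$ acts without inversions and with finite quotient. Its vertex and edge stabilizers are the $G$-conjugates of $\Gamma$ and of the $\Gamma_i$, and $\ell$ vanishes on them. So $\varphi+\ell$ is non-zero on each edge stabilizer, and $D$ has finitely many orbits of edges. Its vertex stabilizers are the conjugates of $F$, and (2) follows from Bass–Serre theory. □

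## 3. Bending up to an accidental parabolic

Here we realize (2.1) as a discrete group in which $u$ is parabolic. We do this first along cusps, which is possible in dimension four. We then do it along closed geodesics, which takes more dimensions but leaves no parabolics in $D$.

**Proposition 3.1.** *There is an admissible group acting on $S^3$.*

*Proof.* The figure-eight knot complement fibers over the circle, and its group has finite index in $PSL(2,\mathbb Z[\omega])$, $\omega=e^{2\pi i/3}$ [Ri]. Let $\Gamma$ be the intersection of this group with the principal congruence subgroup of level 2. The points $\infty,0,1$ are distinct modulo 2, so they give three different cusps of $\Gamma$.

The manifold $\mathbb H^3/\Gamma$ fibers. Let $\varphi$ be the class of a fibration with connected compact fiber $\Sigma_0$ (after truncating the cusps), so that $F=\pi_1\Sigma_0$.

Let $B_1$ be the closed horoball of height at least 1, and $B_2$ its image under $z\mapsto-1/z$. They are tangent at a point $p\in\mathbb H^3$, and their distinct $\Gamma$-translates have disjoint interiors. Let $\Gamma_i$ be the stabilizer of $B_i$, and identify $\mathcal A$ with the family of these translates.

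Now regard $\mathbb H^3$ as a round ball in $S^3$, so that $\Gamma$ acts by Möbius maps and the horoballs are round balls. Let $\sigma_A$ be the inversion in the boundary of $A\in\mathcal A$, and put $P=\mathbb H^3\setminus\bigcup_{\mathcal A}A$.

The set $P$ is open and $\Gamma$-invariant. It is connected: the tangency points form a discrete set, so any path can be rerouted along the horospheres it meets, avoiding those points, and then pushed off them. A non-empty reduced word in the $\sigma_A$ maps $P$ into the ball corresponding to its first letter. Hence (2.1) acts faithfully as a discrete group, and $P\subset\Omega(G)$.

By Lemma 2.3, $D$ is the fundamental group of a surface glued from finitely many copies of $\Sigma_0$, along the boundary circles lying in the first two cusps. The circles in the third cusp remain in the boundary. So $D$ is free of finite rank.

Move $p$ to $\infty$, so that $B_1=\{x_1\le0\}$ and $B_2=\{x_1\ge1\}$. Then $u$ is a translation. Since $D$ is infinite and normal in $G'$, we get $\infty\in\Lambda(G')=\Lambda(D)$. This is (a).

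For large $R$, the neighborhood $U=\{|x|>R\}\cup\{\infty\}$ of $p$ lies in $\mathbb H^3$. It is disjoint from its other $\Gamma$-translates, and meets no ball of $\mathcal A$ except $B_1,B_2$. Let
$$C=\{x_2^2+x_3^2>R^2\},\qquad C_0=C\cap\{0<x_1<1\}\subset P\cap U.$$
The set $C$ is $\Delta$-invariant, and $\Delta C_0$ is dense in it. If $gC\cap C\neq\emptyset$, then some $w\gamma\in\Delta g\Delta$, with $w\in W$ and $\gamma\in\Gamma$, maps a point of $C_0$ into $C_0$. This forces $w=1$ and then $\gamma=1$. Thus
$$gC\cap C=\emptyset\quad\text{for } g\in G\setminus\Delta. \tag{3.1}$$

Let $d\in D\setminus\{1\}$. By Lemma 2.3 and (3.1), $dC\cap C=\emptyset$. The open set $dC$ cannot contain $\infty$, since it would then meet $C$. Also $d\infty\neq\infty$, because a Euclidean similarity cannot move $C$ off itself. So $d(C\cup\{\infty\})$ lies in the solid cylinder $\mathbb R^3\setminus C$. This gives (b) for the slab $\{|x_3|\le2R\}$.

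Finally, $C\subset\Omega(G)$ by (3.1). The connected set $C\cup P$ meets its image under $\sigma_1$, under $\sigma_2$ and under each element of $\Gamma$. So the component of $\Omega(G)$ containing it is $G$-invariant, which gives (c). □

To avoid parabolics we need a convex cocompact group with free fiber. The next lemma assembles known results; compare [Dy, KL].

**Lemma 3.2.** *For some $N$ there is a torsion free, non-elementary, convex cocompact group $\Gamma_0\subset\operatorname{Isom}\mathbb H^N$ which is virtually compact special and has an epimorphism $\varphi:\Gamma_0\to\mathbb Z$ whose kernel is free of finite rank.*

*Proof.* Let $\Gamma_*$ be the graph product, over a hexagon, of cyclic groups of alternating orders 4 and 6. Kapovich [Ka] proved that the fundamental group of a right-angled polygon of finite groups with an even number $\ge6$ of sides has a faithful convex cocompact action on some $\mathbb H^N$. This applies to $\Gamma_*$.

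The group $\Gamma_*$ acts simply transitively on the chambers of a right-angled hexagonal building, whose panels lie in 4 or 6 chambers [Da]. It is hyperbolic and acts geometrically on the associated CAT(0) square complex. Hence it is virtually compact special [Ag2], and so virtually RFRS [Ag1]. Its Euler characteristic is $1-\frac34-\frac36+\frac6{24}=0$.

We check that $b_2^{(2)}(\Gamma_*)=0$. An $\ell^2$ two-cycle is a function $f$ on chambers with zero sum around each panel. Fix a chamber $c$, and let $q_w$ be the number of chambers at Weyl distance $w$ from $c$. By induction on the length of $w$, the sum of $f$ over these chambers is $\pm f(c)$. So
$$\|f\|^2\ge|f(c)|^2\sum_w q_w^{-1}.$$
The last sum is the growth series of the right-angled hexagon group at $(t_1,t_2)=(\frac13,\frac15)$. The reciprocal of that series is $1-3s_1-3s_2+6s_1s_2$, where $s_i=t_i/(1+t_i)$ [Da, Ch. 17]. This vanishes at $(s_1,s_2)=(\frac14,\frac16)$, so the series diverges and $f=0$. As the Euler characteristic is zero, all $\ell^2$-Betti numbers vanish.

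By [Ki, Fi], a virtually RFRS group of type $FP_2(\mathbb Q)$ with $b_i^{(2)}=0$ for $i\le2$ has a finite index subgroup mapping onto $\mathbb Z$ with kernel of type $FP_2(\mathbb Q)$. We may take this subgroup $\Gamma_0$ torsion free. Since $\operatorname{cd}_{\mathbb Q}\Gamma_0\le2$, Fel'dman's theorem [Bi] shows that the kernel has rational cohomological dimension at most one. Being torsion free, it is free [Du]. □

**Proposition 3.3.** *For some $m$ there is an admissible group acting on $S^m$ without parabolic elements.*

*Proof.* **Two geodesics with wide collars.** Choose $t\in\Gamma_0$ with $\varphi(t)\ne0$, and a conjugate $t'$ of $t$, whose axes $A_1,A_2$ are at distance $2r$ with $\sinh r>1$. Let $t_1,t_2$ be high powers of $t,t'$. By the usual broken geodesic estimate, $\Phi=\langle t_1,t_2\rangle$ is free of rank two and quasiconvex, and its elements $g$ satisfy
$$d(A_i,gA_j)\le2r\ \Longrightarrow\ g\in\langle t_i\rangle\langle t_j\rangle. \tag{3.2}$$

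In $\Gamma_0$, the elements with $d(A_i,gA_j)\le 2r$ form finitely many double cosets $\langle t_i\rangle g\langle t_j\rangle$. Quasiconvex subgroups of virtually compact special hyperbolic groups are separable and are virtual retracts [HW]. So there is a finite index subgroup $\Gamma\subset\Gamma_0$ which contains $\Phi$, retracts onto $\Phi$, and satisfies (3.2).

Consequently the stabilizer of $A_i$ in $\Gamma$ is $\Gamma_i=\langle t_i\rangle$, and $A_1,A_2$ are inequivalent. Identify $\mathcal A$ with the family of their translates. Distinct members of $\mathcal A$ are at distance at least $2r$, with equality only for translates of the pair $\{A_1,A_2\}$. By Lemma 2.3 the tilted fiber $D$ is free of finite rank, since now all edge groups are trivial.

**The bending.** Use the hyperboloid models
$$Y=\mathbb H^N\subset\mathbb R^{N,1},\qquad X=\mathbb H^{2N-1}\subset\mathbb R^{N,1}\oplus\mathbb R^{N-1},$$
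and write points as $(y,v)$. For $A\in\mathcal A$, let $\nu_A\subset\mathbb R^{N,1}$ be the orthogonal complement of the plane spanned by $A$, and let $y^A$ be the $\nu_A$-component of $y$. For $y\in Y$ we have $|y^A|=\sinh d(y,A)$.

Let $o$ be the midpoint of the common perpendicular of $A_1$ and $A_2$. Fix a unit vector $e\in\mathbb R^{N-1}$ and linear isometries $J_i:\nu_{A_i}\to\mathbb R^{N-1}$ with $J_i(o^{A_i})=(\sinh r)\,e$. The retraction onto $\Phi$ gives a homomorphism $\kappa:\Gamma\to O(N-1)$ with $\kappa(t_i)=J_it_iJ_i^{-1}$.

Let $\Gamma$ act on $X$ by $\gamma(y,v)=(\gamma y,\kappa(\gamma)v)$. The maps $J_{\gamma A_i}=\kappa(\gamma)J_i\gamma^{-1}$ are then well defined.

Choose the bending angle $\beta\in(0,\pi/2)$ by $\cot(\beta/2)=\sinh r$. Let $\sigma_A$ fix the plane of $A$ and act on $\nu_A\oplus\mathbb R^{N-1}$ by
$$\sigma_A(y^A,v)=\big(\cos\beta\,y^A+\sin\beta\,J_A^{-1}v,\ \ \sin\beta\,J_Ay^A-\cos\beta\,v\big). \tag{3.3}$$
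This isometric involution turns $Y$ through the angle $\beta$ about $A$, and $\gamma\sigma_A\gamma^{-1}=\sigma_{\gamma A}$. Substitution in (3.3) shows that $\sigma_1$ and $\sigma_2$ both fix the null vector $p=(o,e)$. So $\Delta$ preserves every horoball centered at $p$.

**Discreteness.** Put $f(y,v)=|v|$, which on $X$ is the hyperbolic sine of the distance to $Y$. Let $K_A\subset X\cup\partial X$ be the closed set defined by the homogeneous inequality $f\circ\sigma_A\le f$. By the triangle inequality, on $K_A$ we have
$$|y^A|\le\frac{1+\cos\beta}{\sin\beta}\,|v|=|v|\sinh r, \tag{3.4}$$
and equality forces $J_Ay^A=(\sinh r)\,v$.

The nearest point projection $X\to Y$ is $(y,v)\mapsto y/\sqrt{1+|v|^2}$. By (3.4) it maps $K_A\cap X$ into the open $r$-neighborhood of $A$. So the sets $K_A\cap X$ are pairwise disjoint and locally finite.

Suppose $K_A$ and $K_{A'}$, $A\neq A'$, share a point $(y,v)$ at infinity. If $v=0$, it is a common endpoint of $A$ and $A'$, which is impossible. So we may normalize $|v|=1$, $y\in Y$. Then $y$ is within $r$ of both axes, hence $y=\gamma o$ for some $\gamma\in\Gamma$ with $\{A,A'\}=\gamma\{A_1,A_2\}$. The equality case of (3.4) gives $v=\kappa(\gamma)e$. Therefore
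$$K_A\cap K_{A'}\subset\Gamma p\qquad(A\ne A'). \tag{3.5}$$

The set $P=X\setminus\bigcup K_A$ is open, non-empty and $\Gamma$-invariant, and $\sigma_A(X\setminus K_A)\subset K_A$. So a reduced word beginning with $\sigma_A$ maps $P$ into $K_A$. Hence (2.1) acts faithfully and discretely on $X$. The element $u$ has infinite order and preserves the horoballs at $p$, so it is parabolic. As before, $p\in\Lambda(G')=\Lambda(D)$.

**A horoball at $p$.** By (3.2), $o$ is at distance greater than $r$ from all axes other than $A_1,A_2$. Take a small ball $U\subset Y$ about $o$ which is disjoint from its other $\Gamma$-translates and from the $r$-neighborhoods of those axes. The projection to $Y$ extends continuously to $p$, with value $o$. So some open horoball $\mathfrak h$ at $p$ projects into $U$. We claim that
$$g\mathfrak h\cap\mathfrak h=\emptyset\quad\text{for } g\in G\setminus\Delta. \tag{3.6}$$

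Suppose $x,gx\in\mathfrak h$. After moving $x$ slightly, we may assume that its $G$-orbit avoids all the nowhere dense sets $\{f\circ\sigma_A=f\}$. The orbit $\Delta x$ accumulates only at $p$, where $f\to\infty$. So $f$ attains a minimum on it, at a point $x'$. This point lies outside $K_{A_1}\cup K_{A_2}$ and projects into $U$, so $x'\in P$.

In the same way we find $x''\in\Delta gx\cap P$ projecting into $U$. An element $w\gamma\in\Delta g\Delta$ takes $x'$ to $x''$. This forces $w=1$ and then $\gamma=1$, proving (3.6).

**Absence of parabolics.** Let $g\in G$ be parabolic. After squaring, it acts on the tree $T$ without inversion. It fixes no vertex, because $\Gamma$ has no parabolics.

After conjugation, the axis of $g$ in $T$ passes through the base vertex along two edges $A\ne A'$. Then $g^kP\subset K_A$ and $g^{-k}P\subset K_{A'}$ for $k>0$, so the fixed point of $g$ lies in $K_A\cap K_{A'}$. By (3.5) a conjugate of $g$ fixes $p$, and by (3.6) that conjugate lies in $\Delta$. Lemma 2.3(1) now shows that $D$ contains no parabolics.

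**Admissibility.** Pass to the upper half-space model with $p=\infty$ and $\mathfrak h=\{\text{height}>R\}$. By (3.6), no $d\in D\setminus\{1\}$ fixes $\infty$, and its isometric sphere has radius at most $R$.

Extend $D$ to $\mathbb R^m=\mathbb R^{2N-2}\times\mathbb R^2$ in the standard way. Each $d\ne1$ maps the exterior of the $R$-ball about $d^{-1}\infty$ into the $R$-ball about $d\infty$, and both centers lie in $\mathbb R^{2N-2}$. This gives (b) for the slab $\{|x_m|\le2R\}$. For (c), take $O_D=\mathbb R^m\setminus\mathbb R^{2N-2}$. □

## 4. Changing the holonomy at a point of tangency

Let $D$ be admissible. The spheres $\{x_m=1\}\cup\{\infty\}$ and $\{x_m=4\}\cup\{\infty\}$ are tangent at a limit point of $D$. We pair them by the dilation
$$b(x)=4x,$$
and put $H=\langle D,b\rangle$ and $\Pi=\{x\in\mathbb R^m:x_m=1\}$.

**Theorem 4.1.** *The group $H$ has the following properties:*

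(1) *it is discrete and equals $D*\langle b\rangle$, and it has no parabolics if $D$ has none;*

(2) *there is a connected $H$-invariant open set $O$ with $\Pi\subset O\subset\Omega(H)$, such that every compact subset of $O$ has only finitely many $H$-translates meeting $\Pi$;*

(3) *there is no continuous equivariant map $\partial H\to S^m$.*

*Proof.* For $k\neq0$ we have $b^k(Q\cup\{\infty\})\subset S^m\setminus\operatorname{int}Q$. Together with (b), the ping-pong lemma gives $H=D*\langle b\rangle$.

For $a\in\{1,\frac32\}$ put
$$E_a=\{x\in\mathbb R^m: x_m\le a\ \text{ or }\ x_m\ge4a\},\qquad X_a=O_D\setminus\bigcup_{d\in D}dE_a .$$
By (b), the sets $d(E_a\cup\{\infty\})$ are pairwise disjoint. Each is a union of two round balls containing the limit point $d\infty$. Only finitely many of these balls have spherical diameter above any given positive number. Hence
$$\text{each compact subset of }\Omega(D)\text{ meets only finitely many sets }dE_a. \tag{4.1}$$

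So $X_a$ is open and $D$-invariant. It contains the two slabs $\{a<x_m<2\}$ and $\{3<x_m<4a\}$. It is connected, because it is obtained from $O_D$ by removing a locally finite family of disjoint half-spaces, each with a connected collar in $X_a$.

Since $X_a\subset\{a<x_m<4a\}$, we have $b^kdX_a\subset E_a$ for $k\ne0$ and $d\in D$. Induction on the length of a reduced word then gives
$$hX_a\subset\bigcup_{d\in D}dE_a\quad(h\notin D),\qquad\quad hX_a\subset\bigcup_{k\in\mathbb Z}b^kQ\quad(h\notin\langle b\rangle D). \tag{4.2}$$
The first inclusion shows that $hX_a\cap X_a=\emptyset$ for $h\notin D$. So $H$ is discrete and $X_a\subset\Omega(H)$.

An element not conjugate into either free factor is conjugate to a product $d_1b^{k_1}\cdots d_sb^{k_s}$ of non-trivial terms. This product maps $Q\cup\{\infty\}$ into $\operatorname{int}Q$, so it is loxodromic by $(*)$. This proves (1).

Put $O=H(X_1\cup X_{3/2})$. The set $X_1\cup X_{3/2}$ is connected and $D$-invariant, and it meets its $b$-translate in $\{4<x_m<6\}$. So $O$ is connected. It contains $\Pi$, because $b\Pi\subset X_{3/2}$.

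For the finiteness in (2), it suffices to consider a compact set $K\subset X_a$. Suppose $hK$ meets $\Pi$. As $\Pi$ misses every $b^kQ$, (4.2) gives $h=b^kd$ with $d\in D$. Then $dK$ meets $\{x_m=4^{-k}\}$, so $a<4^{-k}<4a$. This forces $k=-1$, and $dK$ meets $\{x_m=4\}\subset E_1$. By (4.1) there are only finitely many such $d$.

Finally, let $\xi:\partial H\to S^m$ be continuous and equivariant. The closed $D$-invariant set $\xi(\partial D)$ contains $\Lambda(D)$. By (a) there are $\eta,\eta'\in\partial D$ with $\xi(\eta)=\infty$ and $\xi(\eta')\in\mathbb R^m$. As $k\to+\infty$, both $b^{-k}\eta$ and $b^{-k}\eta'$ tend to the point $b^{-\infty}\in\partial H$. Their images tend to $\infty$ and to $0$ respectively. This contradiction proves (3). □

## 5. Surface groups with non-locally connected limit sets

We now pass from free groups to closed surface groups and prove the main results.

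**Theorem 5.1.** *There is a discrete closed orientable surface group $S\subset\operatorname{Isom}^+\mathbb H^4$ whose limit set is connected but not locally connected. There is no continuous equivariant map $\partial S\to\partial\mathbb H^4$.*

**Theorem 5.2.** *For all sufficiently large $n$ there is such a group in $\operatorname{Isom}^+\mathbb H^n$ all of whose non-trivial elements are loxodromic.*

**Corollary 5.3.** *Groups as in Theorem 5.1 exist in $\mathbb H^n_{\mathbb R}$ and $\mathbb H^n_{\mathbb C}$ for $n\ge4$, in all quaternionic hyperbolic spaces, and in the Cayley plane.*

The passage is made by the following construction.

**Proposition 5.4.** *Let $H$ be a discrete Möbius group of $S^m$, $m\ge3$, which is free of finite rank at least two. Let $O\subset\Omega(H)\cap\mathbb R^m$ be a non-empty connected invariant open set. Then there are an $H$-invariant family $\mathcal B$ of closed round balls in $O$, with finitely many orbits, and a discrete group $H^+\supset H$ such that:*

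(1) *$H^+$ is isomorphic to a cocompact discrete subgroup of $\operatorname{Isom}\mathbb H^2$;*

(2) *$\Lambda(H^+)\subset\Lambda(H)\cup\bigcup_{B\in\mathcal B}B$;*

(3) *every parabolic element of $H^+$ is conjugate into $H$.*

*Proof.* **The necklaces.** Write $H=\pi_1\Sigma$, where $\Sigma$ is a compact orientable surface with boundary elements $w_1,\dots,w_s$. The covering $O\to O/H$ is connected and $m\ge3$. So there are disjoint smoothly embedded loops in $O/H$ which lift to regular curves $c_j:\mathbb R\to O$ with $c_j(\tau+1)=w_jc_j(\tau)$.

For a large even integer $q$ and $0\le i<q$, let $B_{j,i}$ be the ball with center $c_j(i/q)$ and radius $|c_j'(i/q)|/(q\sqrt2)$. Extend by $B_{j,i+q}=w_jB_{j,i}$.

As $q\to\infty$, any bounded number of consecutive balls converges after rescaling, uniformly in $i$, to a straight chain with unit spacing and radii $1/\sqrt2$. In that chain neighbors are orthogonal and all other pairs are disjoint. So the unit vectors $v_i\in\mathbb R^{m+1,1}$ representing the balls $B_{j,i}$ satisfy
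$$\langle v_i,v_{i+1}\rangle\to0,\qquad\langle v_{i-1},v_{i+1}\rangle\to-3.$$

For odd $i$, replace $v_i$ by its normalized orthogonal projection to $\{v_{i-1},v_{i+1}\}^\perp$. The limiting Gram matrix of $v_{i-1},v_{i+1}$ is invertible, so the change tends to zero after rescaling. It is also $w_j$-equivariant.

Let $\mathcal B$ consist of all $H$-translates of the resulting balls. For large $q$ they lie in $O$, and consecutive balls of a chain are exactly orthogonal. All other pairs are disjoint, because the loops are disjoint and embedded.

**The group.** The half-spaces of $\mathbb H^{m+1}$ over these balls form a locally finite family. Their complement is an $H$-invariant right-angled polyhedron $P$. By the Poincaré–Vinberg theorem [V], the reflections in its faces generate a discrete right-angled Coxeter group $V$ with fundamental chamber $P$.

So $H^+=V\rtimes H$ is discrete. It is obtained from $H$ by adding generators $r_{j,i}$ with relations
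$$r_{j,i}^2=(r_{j,i}r_{j,i+1})^2=1,\qquad w_jr_{j,i}w_j^{-1}=r_{j,i+q}.$$
This is the orbifold group of $\Sigma$ with each boundary circle divided into $q$ mirrors meeting at right angles. That orbifold is closed and hyperbolic, which proves (1).

An element of $H^+\setminus H$ maps the interior of $P$ into one of the half-spaces. These half-spaces accumulate only on $\Lambda(H)$, which proves (2).

**Parabolics.** The group $V$ acts by reflections both on $\mathbb H^{m+1}$ and, by (1), on $\mathbb H^2$. Chambers, walls, and inclusions of half-spaces correspond in the two actions.

Let $g\in H^+$ have infinite order and not be conjugate into $H$. Its axis in $\mathbb H^2$ does not lie in an open chamber. So it crosses some wall transversally; if the axis is itself a wall, it is crossed at the corners. Hence $g^k\mathfrak s\subsetneq\mathfrak s$ for some half-space $\mathfrak s$ of $V$ and some $k>0$.

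Only finitely many half-spaces of $V$ lie between these two. Choose
$$\mathfrak s\supset\mathfrak s_1\supsetneq\mathfrak s_2\supset g^k\mathfrak s$$
with none strictly between $\mathfrak s_1$ and $\mathfrak s_2$.

The walls of $\mathfrak s_1$ and $\mathfrak s_2$ carry faces of a common chamber. To see this, take a shortest gallery from a chamber with a face on the first wall to a chamber with a face on the second. A wall crossed by this gallery cannot meet either of the two walls, for reflecting part of the gallery in it would shorten the gallery. So it would separate them, contrary to our choice.

Non-adjacent faces of $P$ correspond to disjoint closed balls. Therefore $g^k$ maps the closed ball at infinity of $\mathfrak s$ into its interior. By $(*)$, $g$ is loxodromic. □

*Proof of Theorems 5.1 and 5.2.* Take an admissible group $D$ from Proposition 3.1 or Proposition 3.3, respectively. Let $H$ and $O$ be given by Theorem 4.1; note that $O\subset\mathbb R^m$, since $\infty\in\Lambda(H)$. Let $H^+$ be given by Proposition 5.4.

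Choose an orientation preserving subgroup $S\subset H^+$ of finite index which is a closed orientable surface group. Its limit set $\Lambda=\Lambda(H^+)$ is connected by Lemma 2.1. In the second case $S$ has no parabolics, by Theorem 4.1(1) and Proposition 5.4(3). It may be regarded as acting on $\mathbb H^n$ for any $n\ge m+1$.

We show that $\Lambda$ is not locally connected. The hyperplane $\Pi$ misses $\Lambda(H)$, and by Theorem 4.1(2) it meets only finitely many balls of $\mathcal B$. By Proposition 5.4(2), $\Lambda\cap\Pi$ lies in some ball $\{|x|\le M\}$. Since $\Lambda$ is $b$-invariant,
$$\Lambda\cap\{x_m=4^{-k}\}\subset\{|x|\le4^{-k}M\}\qquad\text{for all }k. \tag{5.1}$$

By (a), there are points $y_j\in\Lambda(D)\cap Q$ tending to $\infty$. Choose $k_j\to\infty$ so that $z_j=4^{-k_j}y_j\in\Lambda$ satisfies $1\le|z_j|<4$. After passing to a subsequence, $z_j\to z\in\Lambda$. Here $|z|\ge1$, the last coordinate of $z$ is zero, and that of $z_j$ is at least $2\cdot4^{-k_j}$.

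Suppose $z$ had a connected neighborhood in $\Lambda$ lying within distance $\frac12$ of $z$. For large $j$ it would contain $z_j$, and so it would meet the hyperplane $\{x_m=4^{-k_j}\}$ at a point of norm at least $\frac12$. This contradicts (5.1). Hence $\Lambda$ is not locally connected at $z$.

Finally, $S$ acts minimally on the circle $\partial S$. So the image of a continuous equivariant map $\partial S\to S^m$ would be exactly $\Lambda$. A continuous image of a circle in $S^m$ is locally connected, so there is no such map. □

*Proof of Corollary 5.3.* Each listed space contains a totally geodesic real hyperbolic 4-space, up to scale. It is preserved by a group of isometries isomorphic to $SO^\circ(4,1)$ or to its double cover $Sp(1,1)$. The obstruction to lifting $S$ to the double cover lies in $H^2(S;\mathbb Z/2)$ and vanishes on a subgroup of index two. The lifted group is discrete and has the same limit set. □

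*Remarks 5.5.*

(1) By [Mj1, Mj2], the dimension in Theorem 5.1 cannot be lowered.

(2) The dimension in Theorem 5.2 is $2N+1$, with $N$ from Lemma 3.2. We do not know whether a purely loxodromic example exists in $\mathbb H^4$.

(3) Among rank one symmetric spaces of noncompact type, the results above leave the Problem undecided only for $\mathbb H^2_{\mathbb C}$ and $\mathbb H^3_{\mathbb C}$.
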